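# Past the greedy barrier in every graph of large girth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any $C_4$-free graph with $n$ vertices and maximum degree $d$, and keep each vertex independently with probability $p$, where $1/d\ll p\le d^{-1/2}$. We prove that the expected independence number of the resulting graph is at least $(2-o(1))\,n\log(pd)/d$. The constant 2 is optimal. It is twice the constant given by Shearer's theorem, by the greedy algorithm, or by any local algorithm. We also show that, for every $d\ge3$, there is a random colouring of the $d$-regular tree that can be modelled on every sequence of $d$-regular graphs of growing girth but is not a limit of factors of i.i.d. This answers a question of Backhausz and Szegedy.

## 1. Introduction

Logarithms are natural and $\alpha(G)$ is the independence number. We write $G_p$ for the subgraph of $G$ induced by keeping each vertex independently with probability $p$. Thus $\alpha(G_p)$ is the maximum weight of an independent set under i.i.d. 0/1 weights.

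### Previous results

Gamarnik and Goldberg [GG] computed the weight found by the greedy algorithm on $d$-regular graphs of large girth with i.i.d. vertex weights. For 0/1 weights with random tie-breaking, their formula gives
$$\frac n2\Big(1-\big(1+(d-2)p\big)^{-2/(d-2)}\Big)=(1+o(1))\,\frac{n\log(pd)}d\qquad(pd\to\infty).\tag{1}$$
Shearer's theorem [S], applied to $G_p$, gives the same asymptotic bound for every triangle-free $G$. Later work reached the same constant for the average independent set [DJPR], for graphs with small codegrees [CJMS], and for further classes; see the survey [M, §2].

Random graphs have independent sets twice as large [FŁ]. Whether the constant 2 holds for all locally sparse graphs is a major open problem [M, §2]. Gamarnik and Sudan [GS] and Rahman and Virág [RV] identified a barrier: on regular graphs of large girth, no local algorithm beats the constant 1. To my knowledge, no constant above 1 was known in (1) for arbitrary graphs of large girth, in any range of $p$.

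### New results

**Theorem 1.** *For all $\varepsilon>0$ and $\kappa\in(0,1]$ there is $C$ with the following property. Let $G$ have $n$ vertices and maximum degree at most $d$, and suppose any two vertices have at most $d^{1-\kappa}$ common neighbours. If $pd\ge C$, then*
$$\mathbb E\,\alpha(G_p)\ \ge\ (1-\varepsilon)\,\frac nd\,\min\{2\log(pd),\ \kappa\log d\}.$$

Every $C_4$-free graph qualifies with $\kappa=1$, so (1) is doubled for all $p\le d^{-1/2}$. In particular, a random $d^{-1/2}$ fraction of the vertices already contains an independent set as large, asymptotically, as Shearer's bound for the whole graph.

The constant 2 also holds with no weights at all, if half of the graph is relabelled at random.

**Theorem 2.** *Let $G_1,G_2$ be any $C_4$-free $(d/2)$-regular graphs on the same $n$ vertices, and let $\pi$ be a uniformly random permutation of the vertices. If $d\ge d_0(\varepsilon)$ and $n\ge n_0(d,\varepsilon)$, then*
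$$\mathbb E\,\alpha(G_1\cup\pi G_2)\ge(2-\varepsilon)\,\frac{n\log d}d.$$

In a *local algorithm*, each vertex has an i.i.d. label, consisting of its weight and private randomness. Its output is an isomorphism-invariant measurable function of the labelled ball of some fixed radius around it. We evaluate such algorithms at a vertex $o$ of the $d$-regular tree $T_d$, or equivalently on any $d$-regular graph of sufficiently large girth.

**Theorem 3.** *For every $\varepsilon>0$ there is $C$ such that the following hold when $pd\ge C$.*

*(a) There are $d$-regular graphs of arbitrarily large girth with $\mathbb E\,\alpha(G_p)\le(2+\varepsilon)n\log(pd)/d$.*

*(b) If a local algorithm outputs an independent set $I$ of $(T_d)_p$, then $\mathbb P(o\in I)\le(1+\varepsilon)\log(pd)/d$.*

So Theorem 1 solves the extremal problem asymptotically for $1/d\ll p\le d^{-1/2}$. For $p=d^{-c}$ with any fixed $c\in(0,1)$, local algorithms lose a constant factor on **every** $d$-regular graph of large girth.

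Gamarnik and Goldberg observed numerically that the greedy algorithm is nearly optimal for exponential weights. That distribution turns out to be a critical case. Give the vertices weights $X_v^s$, where $s>0$ is fixed and the $X_v$ are i.i.d. exponential with mean 1. Let $\mathrm{loc}_d$ be the supremum, over local algorithms, of the expected weight found per vertex. Let $\mathrm{opt}_d$ be the limit, as $g\to\infty$, of the infimum of the expected optimum per vertex over $d$-regular graphs of girth at least $g$.

**Corollary 4.** *As $d\to\infty$, we have $\mathrm{loc}_d\sim\frac{(\log d)^{1+s}}{(1+s)d}$, and the greedy algorithm attains this asymptotically. If $s\ge1$, then $\mathrm{opt}_d/\mathrm{loc}_d\to1$. If $s<1$, then $\liminf \mathrm{opt}_d/\mathrm{loc}_d\ge(1+s)2^{-s}>1$.*

The last theorem concerns every fixed degree. A *process* is an automorphism-invariant random colouring of $T_d$ with finitely many colours. It is *local* if it is a weak limit of outputs of local algorithms, or equivalently of factors of i.i.d. It is *universal* if every sequence of finite graphs of maximum degree $d$ converging locally to $T_d$ has colourings whose statistics of coloured $r$-balls converge, for every $r$, to those of the process.

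Local processes are universal. Backhausz and Szegedy [BS, Question 1] asked whether the converse holds.

**Theorem 5.** *For every $d\ge3$ there is a universal process that is not local. Consequently, no sequence of finite graphs converges locally-globally to the Bernoulli graphing of $T_d$.*

Hatami, Lovász and Szegedy [HLS] had conjectured that random regular graphs form such a sequence, and [GS] refuted this for large $d$. Theorem 5 excludes every sequence.

**What is not proved.** We do not improve Shearer's constant for a deterministic unweighted graph, the case $p=1$. In particular we obtain no new bound on $R(3,k)$.

### Method

Run the random greedy algorithm until it has $an/d$ vertices. At time $t\in[0,a]$ it selects available vertices at rate about $e^t/d$. This suggests the bound $(e^a/d)^{|T|}$ for the probability that the output contains a given set $T$, because $T$ could consist of the last vertices chosen.

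We show that the output still behaves like a greedy sequence after a random reordering. This replaces the largest rate by the geometric mean $e^{a/2}/d$, and the halved exponent is the source of the factor two. A non-constructive second moment argument then moves the independent set into the random subset.

Random orderings in counting go back to Radhakrishnan [R], and the nibble goes back to [AKS]. Lemma 8 adapts the planting proof [MNSZ] of the spread lemma (see [FKNP]). Theorem 3(b) adapts arguments of [RV] and Wein [W]. Linear equations were used to obstruct local processes by Austin, Bowen and Shriver [ABS]; the new point in Theorem 5 is universality.

## 2. A well-spread random independent set

For $A\subseteq V(G)$, let $F(A)$ be the set of vertices with no neighbour in $A$.

**Lemma 6 (reordering).** *Let $\mathcal F$ be a family of independent $k$-sets. Suppose that for each $I\in\mathcal F$ and $0\le j<k$, a uniformly random $j$-subset $A$ of $I$ satisfies $\mathbb E|F(A)|\le f_j$. Let $f$ be the geometric mean of $f_0,\dots,f_{k-1}$. Then each set $T$ with $|T|\le k$ lies in at most $e^{2k}(f/k)^{k-|T|}$ members of $\mathcal F$.*

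*Proof.* Put $m=k-|T|$ and $\mu=m/k$. We may assume $m>0$. For an ordering $(u_0,\dots,u_{k-1})$ of a member $I\supseteq T$, put
$$F_j=F(\{u_0,\dots,u_{j-1}\}),\qquad Q=\prod_{j:\,u_j\notin T}\frac1{|F_j|}.$$
Since $I$ is independent, $u_j\in F_j$.

Fix the positions of the elements of $T$, which can be done in $k!/m!$ ways. Then $Q$ is the probability of obtaining our sequence by filling each other position $j$, from left to right, with a uniform element of $F_j$. So the sum of $Q$ over all orderings of all members containing $T$ is at most $k!/m!$. For uniformly random orderings this says
$$\sum_{I\in\mathcal F,\ I\supseteq T}\mathbb E\,Q\le\frac1{m!}.$$

Each event $u_j\notin T$ has probability $\mu$. Applying Jensen's inequality twice gives
$$-\log\mathbb E\,Q\le\sum_j\mu\,\mathbb E\big[\log|F_j|\ \big|\ u_j\notin T\big]\le\sum_j\mu\log\frac{f_j}\mu=m\log\frac f\mu.$$
Hence the number of members containing $T$ is at most $(f/\mu)^m/m!\le(e/\mu^2)^{\mu k}(f/k)^m$. Finally, $(e/\mu^2)^\mu\le e^{1+2/e}\le e^2$. ∎

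We use the following inequality from [GLSS]. Suppose $Y$ is a sum of $m$ indicators that are functions of independent random variables, each variable affecting at most $h$ indicators. Then
$$\mathbb P(|Y-\mathbb EY|\ge z)\le2\exp\big(-2z^2/(hm)\big).\tag{2}$$

**Proposition 7.** *Fix $\kappa\in(0,1]$ and $\delta\in(0,1/4)$, and let $a_0(\delta,\kappa)\le a\le(1-\delta)\kappa\log d$. Let $G$ be $d$-regular with codegrees at most $d^{1-\kappa}$, and let its order $n$ be sufficiently large in terms of these parameters. Then there are an integer $k\in[(1-\delta)an/d,\ an/d]$ and a random independent $k$-set $I$ such that*
$$\mathbb P(T\subseteq I)\le e^{\delta ak}\,\big(e^{a/2}/d\big)^{|T|}\qquad\text{for all }T\subseteq V(G).$$

*Proof.* Both $a$ and $d$ are large in terms of $\delta$ and $\kappa$. Put
$$R=\lceil10a/\delta\rceil,\qquad\gamma=a/R,\qquad d_j=de^{-\gamma j},\qquad q_j=(1-3\gamma)\gamma/d_j.$$
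Then $\delta/20\le\gamma\le\delta/10$, and $d_j\ge d^{1-\kappa+\delta\kappa}$ for $j\le R$.

**Step 1: the process.** Start with $V_0=V(G)$. For every vertex $v$, whether or not it lies in $V_j$, write $D_j(v)=|N(v)\cap V_j|$.

In round $j=0,\dots,R-1$, activate each vertex of $V_j$ independently with probability $q_j$. Let $I_j$ be the set of activated vertices with no activated neighbour. A vertex $v\in V_j$ survives into $V_{j+1}$ if no vertex of its closed neighbourhood $N[v]$ is activated and an independent coin succeeds. The coin has success probability
$$\min\{1,\ e^{-\gamma}(1-q_j)^{-D_j(v)-1}\}.$$

The survival probability is always at most $e^{-\gamma}$. It equals $e^{-\gamma}$ if $D_j(v)\le(1+\gamma)d_j$, since then
$$(1-q_j)^{D_j(v)+1}\ge1-\gamma(1-3\gamma)(1+2\gamma)\ge1-\gamma+\gamma^2\ge e^{-\gamma}.$$
The sets $I_j$ are disjoint, and their union $J$ is independent.

**Step 2: degrees.** Call round $j$ *regular for $v$* if
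$$D_j(v)\ge(1-\gamma)d_j\quad\text{and}\quad D_j(u)\le(1+\gamma)d_j\ \text{ for all }u\in N[v].$$
We claim that, with probability at least $1-e^{-a}$, every round is regular for $v$.

Put $\zeta=\gamma/(2R)$ and consider any vertex $u$. If $u$ is activated in round $j$, then $D_{j+1}(u)=0$. Now condition on the past and on $u$ not being activated, and suppose $D_j(u)\le2d_j$. Then $D_{j+1}(u)$ is a sum of $D_j(u)$ indicators, and each remaining random choice affects at most $d^{1-\kappa}+1$ of them. By (2), it deviates from its conditional mean by more than $\zeta d_{j+1}$ with probability at most $d^{-4}$.

That mean is at most $e^{-\gamma}D_j(u)/(1-q_j)$. It is at least $e^{-\gamma}D_j(u)$ if every neighbour $w$ of $u$ has $D_j(w)\le(1+\gamma)d_j$.

Except with probability $(d+1)Rd^{-4}$, no such deviation occurs in any round for any $u\in N[v]$. Since $q_j\le\zeta/4$, induction then gives $D_j(u)\le(1+2j\zeta)d_j$ for all these $u$. If $v$ is never activated, it also gives $D_j(v)\ge(1-j\zeta)d_j$.

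The probability that $v$ is ever activated is at most $\sum_je^{-\gamma j}q_j\le a/d$. The total failure probability is therefore at most $2a/d\le e^{-a}$, as claimed.

**Step 3: neighbourhoods meet $J$ often.** Regularity of a round is determined before the round begins. In a round that is regular for $v$, Bonferroni's inequality gives
$$\mathbb P\big(N(v)\cap I_j\ne\emptyset\mid\text{past}\big)\ge D_j(v)q_j(1-\gamma)-\tfrac12\big(D_j(v)q_j\big)^2\ge(1-6\gamma)\gamma.$$
Put $b=(1-6\gamma)a$. Conditioning on the rounds in turn, we get for $0\le t<1$
$$\mathbb E(1-t)^{|N(v)\cap J|}\le\big(1-t(1-6\gamma)\gamma\big)^R+e^{-a}\le2e^{-bt}.$$
Since $d|J|=\sum_v|N(v)\cap J|$, we also get $\mathbb E|J|\ge(1-7\gamma)an/d$. In the other direction, $\mathbb E|I_j|\le ne^{-\gamma j}q_j=(1-3\gamma)\gamma n/d$.

Each $|I_j|$, and each count $|\{v:|N(v)\cap J|=i\}|$, is a sum of $n$ indicators determined by random choices within a bounded distance. Their variances are therefore $O(n)$. So for large $n$, with probability at least $1/2$, both of the following hold:
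$$|I_j|\le\gamma n/d\ \text{ for all }j,\qquad|J|\ge(1-8\gamma)an/d;\tag{3}$$
$$\sum_v(1-t)^{|N(v)\cap J|}\le3ne^{-bt}\quad\text{for all }t\in[0,1).\tag{4}$$
Choose $k$ such that (3), (4) and $|J|=k$ hold together with probability at least $1/(2n)$. Then $k$ is in the required range. Let $\mathcal F$ be the family of all independent $k$-sets satisfying (4).

**Step 4: counting.** A given $k$-set can be split into sets $I_0,\dots,I_{R-1}$ in $R^k$ ways. A splitting satisfying (3) is produced with probability at most
$$\prod_jq_j^{|I_j|}\le(\gamma/d)^k\exp\Big(\gamma\sum_jj|I_j|\Big)\le(\gamma/d)^ke^{a^2n/(2d)}\le(\gamma/d)^ke^{(1/2+5\gamma)ak}.$$
Since $R\gamma=a$, it follows that
$$|\mathcal F|\ge\frac1{2n}\Big(\frac{de^{-a/2}}a\Big)^ke^{-5\gamma ak}.\tag{5}$$

A uniform $j$-subset of a $k$-set misses a given $i$-subset with probability at most $(1-j/k)^i$. So by (4), Lemma 6 applies with $f_j=3ne^{-bj/k}$. For large $n$ we have $f\le4ne^{-b/2}$, and hence $f/k\le8(d/a)e^{-a/2+3\gamma a}$.

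Let $I$ be uniform in $\mathcal F$. Dividing the bound of Lemma 6 by (5) gives, for $|T|\le k$,
$$\mathbb P(T\subseteq I)\le2n\,(8e^2a)^k\,e^{8\gamma ak}\,\big(e^{a/2}/d\big)^{|T|}.$$
For large $a$ and $n$, the prefactor is at most $e^{10\gamma ak}\le e^{\delta ak}$. ∎

## 3. Proofs of Theorems 1 and 2

**Lemma 8.** *Let $I_1,I_2$ be random $k$-subsets of an $n$-set, where $k\le n/2$. Suppose that $\mathbb P(T\subseteq I_i)\le K_i\sigma_i^{|T|}$ for all $T$, and that $\rho:=\sigma_1\sigma_2n/k\le1$. For $\varepsilon\in(0,1)$ put $\Delta=K_1K_2(4e\rho^\varepsilon)^k$. Then a uniformly random permutation $\pi$ satisfies*
$$\mathbb E\max|J_1\cap\pi J_2|\ge k\big(1-\varepsilon-2\sqrt\Delta-k/n\big),$$
*where the maximum is over possible values $J_1$ of $I_1$ and $J_2$ of $I_2$.*

*Proof.* Take $I_1$ and $I_2$ independent. For a fixed permutation $\tau$, put $Z(\tau)=\binom nk\mathbb P(\tau I_2=I_1)$.

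Now sample $I_1,I_2$, and then choose $\tau$ uniformly subject to $\tau I_2=I_1$. The law of $\tau$ has density $Z$ with respect to the uniform law. Hence $\mathbb P(Z(\tau)\le\sqrt\Delta)\le\sqrt\Delta$.

Given $\tau$, draw an independent sample $(J_1,J_2)$ from the conditional law of $(I_1,I_2)$. Its density with respect to the original product law is $\binom nk\mathbf 1[\tau J_2=J_1]/Z(\tau)$.

Two independent copies of $I_i$ meet in exactly $t$ points with probability at most $\binom ktK_i\sigma_i^t$. A permutation can map $I_2$ to $I_1$ and $J_2$ to $J_1$ only if $|I_1\cap J_1|=|I_2\cap J_2|$. If this common value is $t$, the proportion of permutations that do so is $1/\big(\binom nk\binom kt\binom{n-k}{k-t}\big)$. Therefore
$$\mathbb P\big(|I_1\cap J_1|\ge\varepsilon k,\ Z(\tau)>\sqrt\Delta\big)\le\frac{K_1K_2}{\sqrt\Delta}\sum_{t\ge\varepsilon k}\binom kt(\sigma_1\sigma_2)^t\frac{\binom nk}{\binom{n-k}{k-t}}.$$
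The last ratio is at most $(en/k)^k(2k/n)^{k-t}\le(2e)^k(n/k)^t$, so the right side is at most $\sqrt\Delta$. Thus
$$\mathbb E|I_1\cap J_1|\le(\varepsilon+2\sqrt\Delta)k.$$

It remains to undo the planting. Let $U$ be a uniform $k$-set, independent of everything else. Choose a permutation $\phi$, depending only on $I_1$ and $U$, that maps $I_1$ to $U$ and fixes every point outside $I_1\cup U$. Put $\pi=\phi\tau$.

Given $I_1,I_2,U$, the permutation $\pi$ is uniform among those mapping $I_2$ to $U$. Hence $\pi$ is uniform. Finally,
$$J_1\cap\pi J_2=J_1\cap\phi J_1\supseteq J_1\setminus(I_1\cup U),$$
and $\mathbb E|J_1\cap U|=k^2/n$. ∎

**Proof of Theorem 1.** We first reduce to regular graphs of arbitrarily large order. Put $h=\sum_v(d-\deg v)$. Take a large $h$-regular bipartite graph $H$ without 4-cycles, and properly colour its edges with $h$ colours. Distribute the colours among the vertices of $G$ so that $v$ owns $d-\deg v$ of them.

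Place a copy of $G$ at each vertex of $H$. For each edge of $H$, join the two corresponding copies of the vertex that owns its colour. The resulting graph $G'$ is $d$-regular. No new edge lies in a 4-cycle, so the codegree bound is preserved. An independent set of $G'_p$ is independent within each copy, so it suffices to prove the theorem for $G'$.

So assume that $G$ is regular, and let $n\to\infty$ with $d$ and $p$ fixed. Take $\varepsilon<1/4$ and put
$$L=\log(pd),\qquad a=(1-\varepsilon)\min\{2L,\kappa\log d\},\qquad\delta=\varepsilon^2/8.$$
If $C$ is large, then so is $a$. Let $I_1$ and $k$ be given by Proposition 7. Fix a set $S_0$ of $m=\lceil pn/2\rceil\ge k$ vertices, and let $I_2$ be a uniform $k$-subset of $S_0$.

Lemma 8 applies with $K_1=e^{\delta ak}$, $\sigma_1=e^{a/2}/d$, $K_2=1$ and $\sigma_2=k/m$. Here
$$\rho\le2e^{a/2-L}\le2e^{-\varepsilon a/2},\qquad\Delta\le\big(8e\cdot e^{-3\varepsilon^2a/8}\big)^k=o(1).$$
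So the uniform $m$-set $\pi S_0$ contains an independent set of expected size at least $(1-\varepsilon-a/d-o(1))k$.

With probability $1-o(1)$, the graph $G_p$ has at least $m$ vertices. Conditional on this, a random $m$-subset of its vertices is a uniform $m$-set. Hence $\mathbb E\,\alpha(G_p)\ge(1-3\varepsilon)an/d$. Rescaling $\varepsilon$ completes the proof. ∎

**Proof of Theorem 2.** Take $\varepsilon<1/4$, and put $h=d/2$, $a=(1-\varepsilon)\log h$ and $\delta=\varepsilon^2/8$. Apply Proposition 7 to $G_1$ and $G_2$. Discard elements from the larger random set so that both have the same size $k\ge(1-\delta)an/h$.

Lemma 8 applies with $K_i=e^{2\delta ak}$ and $\sigma_i=e^{a/2}/h$. Since $n/k\le h$,
$$\rho\le e^a/h\le e^{-\varepsilon a},\qquad\Delta\le\big(4e\cdot e^{-\varepsilon^2a/2}\big)^k=o(1).$$
Each set $J_1\cap\pi J_2$ is independent in $G_1\cup\pi G_2$. The expected independence number is therefore at least $(1-4\varepsilon)n\log h/h$. Since $\log h/h=(2-o(1))\log d/d$, rescaling $\varepsilon$ completes the proof. ∎

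## 4. Upper bounds and general weights

We use the $d$-regular configuration model on $n$ vertices, with $d$ fixed and $n\to\infty$. For each fixed $g$, it has girth at least $g$ with probability bounded away from zero [B].

**Lemma 9.** *Fix a colouring of the vertices with boundedly many colours, and a symmetric set of forbidden colour pairs. Suppose a proportion $\varphi$ of all ordered vertex pairs is forbidden. Then the probability that no edge joins a forbidden pair is at most $n^{O(1)}e^{-\varphi dn/2}$.*

*Proof.* Draw $dn$ independent colours according to the colour frequencies, and pair consecutive draws. No pair is forbidden with probability $(1-\varphi)^{dn/2}$. With probability at least $n^{-O(1)}$, the frequencies among the draws are exactly right. Conditional on that event, the pairs have the law of the colour pairs in the configuration model. ∎

**Proof of Theorem 3.** Put $L=\log(pd)$ and assume $\varepsilon<1$.

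(a) With high probability at most $2pn$ vertices are kept. Put $k=\lceil2Ln/d\rceil$. By Lemma 9, the expected number of independent $k$-sets among the kept vertices is then at most
$$n^{O(1)}(2epn/k)^ke^{-dk^2/(2n)}\le n^{O(1)}(e/L)^k=o(1).$$
Now condition on large girth and average over the graph.

(b) Suppose the bound fails. By thinning the output, we may assume $\mathbb P(o\in I)=\mu:=(1+\varepsilon)L/d$. Put $\nu=\varepsilon L/(2d)$ and $m=\lceil20/\varepsilon^2\rceil$. For large $C$ we have $m\mu\le1/2$, $L\ge m^2$ and $d\nu\ge2e$.

Resample each label independently at rate 1. Let $S(t)$ be the set of kept vertices at time $t$, and let $I(t)\subseteq S(t)$ be the output. Set $t_0=0$. Given $t_0,\dots,t_{j-1}$, where $j\le m$, consider
$$t\mapsto\mathbb P\Big(o\in I(t)\setminus\bigcup_{i<j}I(t_i)\Big).$$
This function is continuous and vanishes at $t_{j-1}$. As $t\to\infty$ it tends to a limit of at least $\mu(1-m\mu)>\nu$. Choose $t_j>t_{j-1}$ at which it equals $\nu$.

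Run the algorithm at these times on the configuration model conditioned on large girth. With high probability $|S(t_j)|\le2pn$ for all $j$, and we obtain independent sets $I_j\subseteq S(t_j)$ of size $(\mu+o(1))n$. For $j\ge1$, the new part $N_j=I_j\setminus\bigcup_{i<j}I_i$ has size $(\nu+o(1))n$.

We show that such sets are exponentially unlikely to exist. Fix the sets $S(t_j)$, which are independent of the graph. Choose $I_0$, then the sets $N_j$, then the sets $I_j\setminus N_j$. Since $2ep/\nu\le e^L$, the number of choices is at most
$$\exp\big(n(\mu L+m\nu L+m^2\mu+o(1))\big).$$
No edge may join $N_j$ to $I_j\setminus N_j$, and these sets of pairs are disjoint for different $j$. Colour each vertex by the list of sets $I_j$ containing it. Lemma 9 applies with $\varphi=2m\nu(\mu-\nu)+o(1)$.

Since $d(\mu-\nu)=(1+\varepsilon/2)L$, the expected number of admissible tuples is at most
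$$\exp\big(n(\mu L+m^2\mu-m\nu\varepsilon L/2+o(1))\big).$$
As $m\nu\varepsilon/2\ge5\mu/2$ and $L\ge m^2$, this is exponentially small, a contradiction. ∎

**Proof of Corollary 4.** Put $\ell=\log d$. By [GG, Corollary 1], the greedy algorithm finds weight
$$\int_0^\infty y^s\big(1+(d-2)e^{-y}\big)^{-d/(d-2)}e^{-y}\,dy$$
per vertex, and by [GG, §3] it is a limit of local algorithms. The integrand is $(1+o(1))y^s/d$ uniformly for $y\le\ell-\log\ell$. This gives the lower bound on $\mathrm{loc}_d$.

A local algorithm with output $I$ finds weight $\int_0^\infty sy^{s-1}\mathbb P(o\in I,\,X_o>y)\,dy$ per vertex. By Theorem 3(b) with $p=e^{-y}$, this is at most
$$\frac{1+\varepsilon}d\int_0^\ell sy^{s-1}(\ell-y)\,dy+\int_{\ell-\log C}^\infty sy^{s-1}e^{-y}\,dy=(1+\varepsilon+o(1))\frac{\ell^{1+s}}{(1+s)d}.$$

Apply Theorem 1 to the vertices with $X_v>\ell/2$, for which $p=d^{-1/2}$. It gives $\mathrm{opt}_d\ge(2^{-s}-o(1))\ell^{1+s}/d$, which settles the case $s<1$.

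For $s\ge1$, let $M(y)$ be the maximum of $\sum_{v\in I}(X_v-y)$ over independent sets $I$ in the configuration model conditioned on large girth. Put $\theta=1-1/\ell$. For $0\le y\le\ell$ we have $\mathbb Ee^{\theta(X_v-y)}\le\ell e^{1-y}$. Summing over sets of size $zn/d$ and using Lemma 9, we get
$$\mathbb Ee^{\theta M(y)}\le n^{O(1)}\max_{z\ge0}\ \exp\Big(\frac nd\big(z(\ell-y+\log\ell+2)-z\log z-z^2/2\big)\Big).$$
By Jensen's inequality, for large $n$,
$$\mathbb EM(y)\le\frac nd\Big(\frac{(\ell-y)^2}2+O(\ell\log\ell)\Big)\qquad(0\le y\le\ell).$$
For $y>\ell$ we use the trivial bound $\mathbb EM(y)\le ne^{-y}$.

For $s=1$, take $y=0$. For $s>1$, the identity $x^s=\int_0^\infty s(s-1)y^{s-2}(x-y)_+\,dy$ bounds the optimum by $\int_0^\infty s(s-1)y^{s-2}M(y)\,dy$. In both cases $\mathrm{opt}_d\le(1+o(1))\ell^{1+s}/((1+s)d)$. Since $\mathrm{opt}_d\ge\mathrm{loc}_d$, the proof is complete. ∎

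## 5. A universal process that is not local

Fix $d\ge3$ and a prime $q$. Given a graph $G$, let $H$ be the graph joining vertices at distance exactly 2 in $G$. We colour each vertex $v$ with a pair $(x_v,y_v)\in\mathbb F_q^2$, and consider the equations
$$\sum_{u\in N_H(w)}(x_u+y_wy_u)=y_wx_w.\tag{$E_w$}$$
Call a vertex $v$ *good* if $(E_w)$ holds for every $w\in N_G(v)$ and the values $y_w$, $w\in N_G(v)$, are distinct. Otherwise call it *bad*.

**Lemma 10.** *There is $\theta>0$, depending only on $d$, such that for every $q$, every local algorithm on $T_d$ leaves $o$ bad with probability greater than $\theta$.*

*Proof.* Put $\eta=1/(4+12d)$. There is $c>0$ such that, with high probability, every set $A$ of at most $cn$ vertices in a random $d$-regular graph spans at most $(1+\eta)|A|$ edges [HLW, §4.6]. So there are graphs of arbitrarily large girth with this property. Put $c_0=c/(2+3d)$ and $\theta=\min\{c_0/5,1/10\}$.

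Suppose an algorithm leaves $o$ bad with probability at most $\theta$. Resample the labels at rate 1, and let $f(t)$ be the probability that the colours of $o$ at times $0$ and $t$ differ. We claim that
$$f(t)\le c_0\quad\Longrightarrow\quad f(t)\le4\theta.\tag{6}$$

Run the algorithm at both times on one of the graphs above. With high probability, the set $U$ on which the two colourings differ has size $(f(t)+o(1))n$, and each colouring has at most $(\theta+o(1))n$ bad vertices.

Call a directed edge $uv$ with $u\in U$ *blocked* if some path of length at most 4 starting with $uv$ ends in $U$. Choose one such path for each blocked edge, and let $P$ be the union of these paths and $U$. Then $|V(P)|\le(1+3d)|U|\le cn$. Every vertex of $P$ outside $U$ has degree at least 2 in $P$. So the number of blocked edges is at most
$$2|E(P)|-2(|V(P)|-|U|)\le2|U|+2\eta|V(P)|\le\tfrac52|U|.$$
Since $d\ge3$, at least $|U|/2$ directed edges starting in $U$ are unblocked. Their heads are distinct.

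Let $uv$ be unblocked, and suppose $v$ is good in both colourings. For each $w\in N_G(v)\setminus\{u\}$, the vertex $u$ is the only one appearing in $(E_w)$ whose colour changes. Subtracting the two equations gives
$$(x_u-x'_u)+y_w(y_u-y'_u)=0.$$
This holds for two distinct values of $y_w$, which contradicts $u\in U$. So $v$ is bad in one of the colourings. Hence $|U|/2\le(2\theta+o(1))n$, proving (6).

The function $f$ is continuous, $f(0)=0$ and $4\theta<c_0$. By (6), $f(t)\le4\theta$ for all $t$. Letting $t\to\infty$, two independent runs agree at $o$ with probability at least $1-4\theta$. Some colour therefore has probability at least $1-4\theta$. Two given neighbours of $o$ both have this colour with probability at least $1-8\theta>\theta$, and then $o$ is bad. This is a contradiction. ∎

**Lemma 11.** *For every $\beta\in(0,1)$ and every sufficiently large prime $q$, there is a universal process in which $o$ is bad with probability at most $d\beta+d^2/q$.*

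*Proof.* Let $G$ be a finite graph of maximum degree at most $d$. Then $H$ has maximum degree at most $D=d^2$. Take $q$ so large that $q^{-1/(D(D+1))}\le\beta/2$.

**The colouring.** Choose the $y_v$ independently and uniformly. Independently, put each vertex into a set $W$ with probability $1-\beta$. Given $y$, the equations $(E_w)$ form an affine system in $x$ with symmetric matrix $M=A_H-\operatorname{diag}(y)$, where $A_H$ is the adjacency matrix of $H$.

Call $w\in W$ *redundant* if $\lambda_w\ne0$ for some vector $\lambda$ supported in $W$ with $M\lambda=0$. The rows indexed by the nonredundant vertices of $W$ are linearly independent. Let $x$ be a uniformly random solution of the corresponding equations. We show that the local statistics of $(x,y)$ have the same limit along every sequence $G\to T_d$.

**Large relations are unlikely.** Let $H^2$ join vertices at distance at most 2 in $H$. For a vertex set $B$, a *$B$-relation* is a nonzero vector $\lambda$ whose support is an $H^2$-connected subset of $W$ and for which $M\lambda$ vanishes outside $B$.

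Fix a candidate support $T$, and write $\partial$ for the outer vertex boundary. For $u\in\partial_HT\setminus B$, the condition $(M\lambda)_u=0$ is a nontrivial linear equation on $\lambda$ that does not involve $y$. Each variable occurs in at most $D$ of these equations, so their rank is at least $(|\partial_HT|-|B|)/D$. This leaves at most $q^{|T|-(|\partial_HT|-|B|)/D}$ choices of $\lambda$.

For each choice with support exactly $T$, the conditions at $u\in T\setminus B$ determine the values $y_u$. Also $|\partial_{H^2}T|\le(D+1)|\partial_HT|$. Hence $T$ is the support of a $B$-relation with probability at most
$$q^{2|B|}(1-\beta)^{|T|}q^{-|\partial_HT|/D}\le q^{2|B|}(1-\beta)^{|T|}(\beta/2)^{|\partial_{H^2}T|}.$$

The sum of $(1-\beta/2)^{|T|}(\beta/2)^{|\partial_{H^2}T|}$ over $H^2$-connected sets $T\ni v$ is at most 1, because its terms are the probabilities of the possible clusters of $v$ in site percolation. Therefore
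$$\mathbb P\big(v\text{ lies in the support of a }B\text{-relation with at least }t\text{ nonzero entries}\big)\le q^{2|B|}\Big(\frac{1-\beta}{1-\beta/2}\Big)^t.\tag{7}$$

**Local statistics.** Let $G$ run through a sequence converging locally to $T_d$. Fix $r\ge2$ and choose independent uniform vertices $o_1,o_2$. Let $B$ be the union of their $r$-balls, and $B^-$ the union of their $(r-2)$-balls.

Let $t\to\infty$ sufficiently slowly. By local convergence and (7), the following hold with probability $1-o(1)$:

- the balls of radius $r+4t+6$ around $o_1$ and $o_2$ are disjoint and isomorphic to balls in $T_d$;
- every $B$-relation whose support comes within distance 2 of $B$ has fewer than $t$ nonzero entries.

Such a relation $\lambda$ lies in one of these two trees. Take a vertex $w$ of its support farthest from the root, and a grandchild $u$ of $w$. Then $(M\lambda)_u=\lambda_w\ne0$, so $u\in B$. Thus $M\lambda\ne0$, and $\lambda$ is supported in $B^-$.

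Any vector splits into its $H^2$-components, and their images under $M$ have disjoint supports. Two conclusions follow. First, no vertex of $B$ is redundant. Second, every linear combination of the imposed equations that involves only $x|_B$ is a combination of the equations at $W\cap B^-$.

So, given $y$ and $W$ in this event, $x|_B$ is uniform among the solutions of the equations at $W\cap B^-$. The two coloured $r$-balls are therefore asymptotically independent, and each has a limiting law $\mu_r$ that does not depend on the graph sequence.

By Chebyshev's inequality, the empirical distribution of coloured $r$-balls converges in probability to $\mu_r$. A diagonal argument gives deterministic colourings for which it converges for every $r$. The limit is invariant, being a local limit of colourings of finite graphs, and so it is a universal process. In it, $o$ is good whenever all its neighbours lie in $W$ and have distinct $y$-values. This gives the stated bound. ∎

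**Proof of Theorem 5.** Choose $\beta$ and then $q$ so that $d\beta+d^2/q<\theta$. Whether $o$ is bad depends only on a finite ball. By Lemma 10, every local process therefore leaves $o$ bad with probability at least $\theta$. So the universal process of Lemma 11 is not local.

The measurable colourings of the Bernoulli graphing of $T_d$ are exactly the factors of i.i.d. [HLS, §7]. A sequence converging locally-globally to this graphing would converge locally to $T_d$, and all limits of its colourings would be local. After deleting $o(n)$ edges, we may assume that it has maximum degree $d$. It would then model our universal process, a contradiction. ∎
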